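# The converse of Maurey's extension theorem, and the Hahn–Banach problem for bilinear forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Maurey proved in 1974 that if a Banach space $X$ has type 2, then every operator from a subspace of $X$ into a space of cotype 2 extends to $X$. We prove the converse. We also prove that type 2 is necessary for extending Hilbert-valued Lipschitz maps, and for extending polynomials of any fixed degree at least 3. It is not necessary for extending bilinear forms or Hilbert-valued operators: the dual of the 2-convexified Tsirelson space is a counterexample to both.

## 1. Introduction

Scalars are real, $X$ is an infinite-dimensional Banach space, and subspaces are closed. Operators, multilinear forms and polynomials are continuous.

Following [CN], $X$ has the *Maurey extension property* (MEP) if every operator from a subspace of $X$ into a space of cotype 2 extends to $X$. It has *property $M_2$* if this holds for the target $\ell_2$. Some authors, including those of [CDGPS], use the name MEP for $M_2$.

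### Previous results

Maurey [M] proved that type 2 implies MEP. Whether the converse holds has been open since then. The best previous results known to me are the following.

- Milman and Pisier [MP] proved that $M_2$ implies *weak* type 2.
- Casazza and Nielsen [CN] proved that MEP implies that every operator $\ell_\infty\to X^*$ is 2-summing. They deduced type 2 when $X$ also has the Gaussian average property or the Gordon–Lewis property, in particular when $X$ is a lattice. They asked whether $M_2$ implies MEP.
- Castillo, Defant, García, Pérez-García and Suárez [CDGPS] studied spaces in which every bilinear form on every subspace extends. Type 2 is sufficient, and they showed that $M_2$, hence weak type 2, is necessary. Whether type 2 is necessary is asked in [S1, §3.3].
- If $X$ has a 2-uniformly smooth norm, Lipschitz maps from subsets of $X$ into $\ell_2$ extend to $X$ [B, NPSS]. By Lindenstrauss's linearization [BL, Ch. 7], this extension property implies $M_2$, hence weak type 2.
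- If polynomials of a fixed degree extend from every subspace through a bounded *linear* extension operator, then $X$ is isomorphic to a Hilbert space [FP, CDGPS]. Without linearity, it is unknown whether extension in all degrees forces this [S2].

### New results

**Theorem A.** *A Banach space has the Maurey extension property if and only if it has type 2. Moreover, there is a single subspace $Y_0$ of $L_1$ such that $X$ has type 2 whenever all operators from subspaces of $X$ into $Y_0$ extend to $X$.*

**Theorem B.** *If every Lipschitz map from a subset of $X$ into $\ell_2$ has a Lipschitz extension to $X$, then $X$ has type 2.*

**Theorem C.** *Let $X$ be the dual of the 2-convexified Tsirelson space. For all subspaces $E,F\subset X$, every bilinear form on $E\times F$ extends to $X\times X$, and every operator $E\to\ell_2$ extends to $X$, with a uniform constant. However, $X$ does not have type 2.*

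**Theorem D.** *Fix $k\ge3$. Suppose that every scalar $k$-homogeneous polynomial on every subspace of $X$ extends to one on $X$. (This holds if all $k$-linear forms extend.) Then $X$ has type 2 and is a weak Hilbert space. If $X$ also has an unconditional basis or is a Banach lattice, then $X$ is isomorphic to a Hilbert space.*

Theorems A and C settle Maurey's problem in both of its readings, with opposite answers. They also answer the bilinear question and show that $M_2$ does not imply MEP. By Theorem B, the space in Theorem C admits linear extension into $\ell_2$ but not Lipschitz extension.

Theorems A, B and D rest on one geometric result, Theorem 2 below. It removes the need for unconditional structure.

## 2. Notation and quoted results

We write $|\cdot|$ for Hilbert norms, $(e_i)$ for the standard basis, and $g$ for a standard Gaussian vector. For $u:\ell_2^n\to X$ put
$$\ell(u)=(\mathbb E\|ug\|^2)^{1/2},\qquad a_r(u)=\min\{\|u|_G\|:\operatorname{codim}G<r\},$$
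$$\rho(u)=\inf\Big\{\Big(\sum_j\|ye_j\|^2\Big)^{1/2}:\ u=yw,\quad y:\ell_2^N\to X,\quad \|w:\ell_2^n\to\ell_2^N\|\le1\Big\}.$$
Then $\|u\|\le\rho(u)$, and $\rho(uw)\le\rho(u)$ for contractions $w$. For every operator $A$ from $X$ into a Hilbert space,
$$\|Au\|_{HS}\le\|A\|\min\{\rho(u),\ell(u)\}.\tag{1}$$
The space $X$ has type 2 exactly when $\ell(u)\le C(\sum\|ue_i\|^2)^{1/2}$ for some $C$ and all $u$.

We use two substantial theorems.

**Pisier's theorem** ([P1]; [P2, Chs. 2–3]). If $X$ does not contain $\ell_1^n$'s uniformly, then $X$ is K-convex. Consequently there is $K$ such that for every $u:\ell_2^n\to X$ there is $v:X\to\ell_2^n$ with
$$\ell(v^*)\le K,\qquad \operatorname{tr}(vu)=\ell(u).\tag{2}$$

**Gordon's comparison theorem** [G1]. Let $U_{y,\theta}$ and $V_{y,\theta}$ be centred Gaussian processes with continuous paths on a product of compact metric spaces. Suppose that $\mathbb EU_{y,\theta}U_{y',\theta'}\ge\mathbb EV_{y,\theta}V_{y',\theta'}$ always, with equality when $y=y'$. Then for every continuous function $t$,
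$$\mathbb P\big(\max_\theta U_{y,\theta}\ge t(y)\ \text{for all }y\big)\ge\mathbb P\big(\max_\theta V_{y,\theta}\ge t(y)\ \text{for all }y\big).$$
(The compact case follows from the finite case by approximation.)

## 3. A criterion for type 2

Given a probability vector $p=(p_1,\dots,p_m)$ with positive entries, write
$$\|\alpha\|_1=\sum p_i|\alpha_i|,\qquad \|\alpha\|_2=\Big(\sum p_i\alpha_i^2\Big)^{1/2},\qquad L_2(p)=(\mathbb R^m,\|\cdot\|_2).$$
For $s>0$, call $u:\ell_2^m\to X$ **$s$-large** if, for some such $p$,
$$\|u\alpha\|\ge s\|\alpha\|_1\qquad(\alpha\in\mathbb R^m).$$
Such an operator is injective.

The first lemma is a version with many blocks of Milman's low $M^*$ estimate, proved by Gordon's method [G2]. Its point is that the estimates for the different blocks add up without loss.

**Lemma 1.** *Let $S$ be a compact subset of a Euclidean space $H_1\oplus_2\dots\oplus_2H_r$, with $0\in S$ and $\mathbb E\sup_{y\in S}\langle g,y\rangle\le K$. Let $m_j$ be positive integers with $\sum1/m_j\le1/32$. Then there are subspaces $N_j\subset H_j$ of codimension at most $m_j$ such that*
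$$\sum_j\sqrt{m_j}\,|y_j|\le8K\qquad\text{for all }y\in S\cap\bigoplus_jN_j.$$

*Proof.* Take independent standard Gaussian matrices $\Gamma_j:H_j\to\mathbb R^{m_j}$, vectors $g_j\in H_j$ and $h_j\in\mathbb R^{m_j}$, and scalars $\zeta_j$. For $y\in S$ and unit vectors $\theta_j\in\mathbb R^{m_j}$, put
$$U_{y,\theta}=\sum_j\big(\langle\Gamma_jy_j,\theta_j\rangle+\zeta_j|y_j|\big),\qquad V_{y,\theta}=\sum_j\big(|y_j|\langle h_j,\theta_j\rangle-\langle g_j,y_j\rangle\big).$$
Then
$$\mathbb EU_{y,\theta}U_{y',\theta'}-\mathbb EV_{y,\theta}V_{y',\theta'}=\sum_j\big(|y_j||y_j'|-\langle y_j,y_j'\rangle\big)\big(1-\langle\theta_j,\theta_j'\rangle\big).$$
This is nonnegative and vanishes when $y=y'$.

By Chebyshev's inequality,
$$\sum_j\mathbb P\big(|h_j|<\tfrac12\sqrt{m_j}\big)\le\sum_j\frac{32}{9m_j}\le\frac19,\qquad \sum_j\mathbb P\big(\zeta_j>\tfrac14\sqrt{m_j}\big)\le\sum_j\frac8{m_j}\le\frac14.$$
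By Markov's inequality, $\sup_S\sum\langle g_j,y_j\rangle\le2K$ with probability at least $1/2$. So, with probability at least $7/18$,
$$\max_\theta V_{y,\theta}\ge\tfrac12\sum_j\sqrt{m_j}|y_j|-2K\qquad\text{for all }y\in S.$$
By Gordon's theorem the same holds for $U$. Since $7/18>1/4$, it holds for some outcome in which $\zeta_j\le\frac14\sqrt{m_j}$ for all $j$. For this outcome,
$$\sum_j|\Gamma_jy_j|\ge\tfrac14\sum_j\sqrt{m_j}|y_j|-2K\qquad(y\in S).$$
Take $N_j=\ker\Gamma_j$. ∎

**Theorem 2.** *Let $X$ be K-convex, with $K$ as in (2). For every nonzero $u:\ell_2^n\to X$ there is an isometric embedding $w:\ell_2^m\to\ell_2^n$ such that $uw$ is $s$-large with $s\ge\ell(u)/(512K)$.*

*Proof.* If $\|u\|\ge\ell(u)/(512K)$, take $m=1$. Assume otherwise.

Choose $v$ as in (2). By polar decomposition, we may compose $v$ with an orthogonal map so that $D=vu$ is positive semidefinite. This leaves $\ell(v^*)$ unchanged and does not decrease the trace. Let $d_1\ge d_2\ge\cdots$ be the eigenvalues of $D$, continued by zeros, and fix a corresponding orthonormal eigenbasis. Since $\|v\|\le\ell(v^*)$, we have $d_1\le K\|u\|\le\ell(u)/512$. Hence
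$$\sum_{i>256}d_i\ge\ell(u)/2.$$

For $j\ge7$ put $m_j=2^{j-1}$ and $\delta_j=d_{2^{j+1}}$. Then $\sum1/m_j=1/32$, and
$$\sum_{j\ge7}m_j\delta_j\ge\frac14\sum_{j\ge7}\ \sum_{2^{j+1}<i\le2^{j+2}}d_i\ge\frac{\ell(u)}8.\tag{3}$$
Keep only those $j$ with $\delta_j>0$. Let $H_j$ be the span of the eigenvectors with indices in $(2^j,2^{j+1}]$. Thus $\dim H_j=2m_j$, $DH_j=H_j$, and $|Dx|\ge\delta_j|x|$ on $H_j$.

Apply Lemma 1 to $S=\overline{v(B_X)}\cap\bigoplus H_j$. This is allowed because $\sup_S\langle g,y\rangle\le\|v^*g\|$. Choose $G_j\subset H_j$ of dimension $m_j$ with $DG_j\subset N_j$.

Let $x=\sum x_j$ with $x_j\in G_j$. Then $v(ux)=\sum Dx_j$ belongs to $\bigoplus N_j$. By homogeneity,
$$8K\|ux\|\ge\sum_j\sqrt{m_j}\,|Dx_j|\ge\sum_j\delta_j\sqrt{m_j}\,|x_j|\ge\sum_j\delta_j\sum_{i=1}^{m_j}|\langle x_j,b_{ji}\rangle|,$$
where $(b_{ji})_i$ is an orthonormal basis of $G_j$. Let $w$ send the standard basis to the vectors $b_{ji}$. By (3), $uw$ is $s$-large with
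$$s=\frac1{8K}\sum_jm_j\delta_j\ge\frac{\ell(u)}{64K}.\qquad∎$$

**Corollary 3.** *Suppose there is $C$ such that $s\le C\rho(u)$ whenever $u:\ell_2^m\to X$ is $s$-large. Then $X$ has type 2.*

*Proof.* Suppose that unit vectors $x_1,\dots,x_n$ satisfy $\|\sum\alpha_ix_i\|\ge\frac12\sum|\alpha_i|$. The map $e_i\mapsto x_i$ is then $(n/2)$-large and has $\rho\le\sqrt n$, so $n\le4C^2$. By Pisier's theorem, $X$ is K-convex. Theorem 2 now gives, for every $u\neq0$,
$$\ell(u)\le512KC\rho(uw)\le512KC\Big(\sum\|ue_i\|^2\Big)^{1/2}.\qquad∎$$

## 4. Proof of Theorem A

The next lemma is a standard uniformity argument; compare [CN, §1] and [FP].

**Lemma 4.** *Fix a Banach space $Y$ and $k\ge1$. Suppose that every $k$-homogeneous polynomial from a subspace of $X$ into $Y$ extends to $X$. Then there is $\lambda$ with the following property. For all finite-dimensional $F\subset X$ and Euclidean $H$, every $Y$-valued $k$-homogeneous polynomial $P$ on a subspace of $F\oplus_1H$ extends to $F\oplus_1H$ with norm at most $\lambda\|P\|$.*

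*Proof.* Recall Mazur's lemma: for finite-dimensional $G\subset X$ there is a finite-codimensional $Z$ with $\|x\|\le2\|x+z\|$ for $x\in G$ and $z\in Z$.

We claim that, for some finite-codimensional $X_0$, polynomials on finite-dimensional subspaces of $X_0$ extend to $X$ with a uniform constant. Suppose not. Using Mazur's lemma, choose inductively finite-dimensional subspaces $G_n$ that form a Schauder decomposition of their closed span, with coordinate projections $\|Q_n\|\le4$. Choose them to carry polynomials $P_n$ with $\|P_n\|\le2^{-n}$, all of whose extensions have norm at least $n$. Then $\sum P_n\circ Q_n$ has no extension, a contradiction.

Since $X_0$ has finite codimension, $F\oplus_1H$ embeds with uniformly bounded distortion into some $F_0\oplus_1H'$, where $F_0\subset X_0$ is finite-dimensional and $H'$ is Euclidean. By Mazur's lemma and Dvoretzky's theorem, the latter space embeds into $X_0$ with uniformly bounded distortion. The lemma follows. ∎

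Say that **$(X,Y)$ splits with constant $\lambda$** if the following holds. Let $E\subset X$ be finite-dimensional and $H$ Euclidean, and let $h:E\to H$ and $T:E\to Y$ be linear maps with
$$\|Tx\|\le\|x\|+|hx|\qquad(x\in E).\tag{4}$$
Then there are operators $T_1:X\to Y$ and $T_2:H\to Y$ with
$$T=T_1|_E+T_2h,\qquad \|T_1\|,\|T_2\|\le\lambda.\tag{5}$$

Condition (4) says that $T$ is a contraction on the graph of $h$ in $X\oplus_1H$, and (5) is an extension from this graph. If $\dim Y<\infty$, it suffices by compactness to extend to $F\oplus_1H$ for each finite-dimensional $F\supset E$.

*Proof of Theorem A.* Type 2 implies MEP by [M]. For the converse we use the target spaces and the splitting argument of Casazza and Nielsen [CN, §2], who credit Kalton for drawing their attention to spaces of this kind.

Let $Y_{p,\varepsilon}$ be $\mathbb R^m$ with the norm $\|\alpha\|_1+\varepsilon\|\alpha\|_2$. Let $Y_0$ be the $\ell_1$-sum of these spaces over all $m$ and all rational $p$ and $\varepsilon>0$. Since $\ell_2$ embeds isometrically into $L_1$, so does $Y_0$. In particular, $Y_0$ has cotype 2.

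Suppose that all $Y_0$-valued operators on subspaces of $X$ extend. Every $Y_{p,\varepsilon}$ is 2-isomorphic to a 1-complemented subspace of $Y_0$. By Lemma 4 with $k=1$, all pairs $(X,Y_{p,\varepsilon})$ split with a common constant $\lambda$. Put $\varepsilon=1/(2\lambda)$.

Let $u$ be $s$-large with respect to $p$. On its range define
$$T(u\alpha)=s\alpha\in Y_{p,\varepsilon},\qquad h(u\alpha)=s\varepsilon\alpha\in L_2(p).$$
Then (4) holds, so $s\alpha=T_1u\alpha+s\varepsilon T_2\alpha$. Take $\alpha=\sigma\in\{\pm1\}^m$. Since $\|\sigma\|_1=\|\sigma\|_2=1$,
$$s\le\|T_1u\sigma\|_1+s\varepsilon\lambda\le\|T_1u\sigma\|_2+s/2.$$
As a map into $L_2(p)$, $T_1$ has norm at most $\lambda/\varepsilon=2\lambda^2$. Averaging over $\sigma$ and using (1) gives $s\le4\lambda^2\rho(u)$. By Corollary 3, $X$ has type 2. ∎

## 5. Proof of Theorem B

There is $\lambda\ge1$ such that every 1-Lipschitz map from a finite subset of $X$ into $\ell_2$ has a $\lambda$-Lipschitz extension. Otherwise, take 1-Lipschitz maps $f_n$ on finite sets $A_n$ with no $n$-Lipschitz extension. After scaling and translating, $0\in A_n\subset B_X$ and $f_n(0)=0$. Move $A_n$ to $A_n+4nx_0$, where $\|x_0\|=1$. The union of the resulting maps is 1-Lipschitz and has no Lipschitz extension.

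Let $u$ be $s$-large with respect to $p$, and put $Q=[-1,1]^m$. Define $f:u(Q)\to L_2(p)$ by $f(u\alpha)=s\alpha$. Since $\|\alpha-\beta\|_2^2\le2\|\alpha-\beta\|_1$ on $Q$,
$$\|f(x)-f(x')\|_2^2\le2s\|x-x'\|.\tag{6}$$

Following an idea of Johnson and Lindenstrauss [JL], we restrict this Hölder map to a net. Choose $\delta$ with $\sqrt{2\delta}=1/(8\lambda)$, and let $A$ be a maximal $\delta s$-separated subset of $u(Q)$. By (6), $f|_A$ is $\sqrt{2/\delta}$-Lipschitz. It therefore has an extension $\tilde f:X\to L_2(p)$ with Lipschitz constant at most $L=\lambda\sqrt{2/\delta}=16\lambda^2$. On $u(Q)$,
$$\|\tilde f-f\|_2\le L\delta s+\sqrt{2\delta}\,s\le s/4.\tag{7}$$

Fix a factorization $u=yw$ with $\|w\|\le1$. On the finite-dimensional range of $y$, convolution approximates $\tilde f$ uniformly by smooth $L$-Lipschitz maps $\varphi$. At every point,
$$\|D(\varphi\circ u)\|_{HS}\le L\Big(\sum\|ye_j\|^2\Big)^{1/2}.$$
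For uniform measure on $Q$, the Poincaré inequality gives $\mathbb E\|\psi-\mathbb E\psi\|_2^2\le\mathbb E\|D\psi\|_{HS}^2$. Hence the standard deviation of $\tilde f\circ u$ is at most $L\rho(u)$.

The standard deviation of $f\circ u$ is $s/\sqrt3$. By (7), $s/\sqrt3\le L\rho(u)+s/4$, so $s\le64\lambda^2\rho(u)$. Corollary 3 completes the proof. ∎

Lattices of type 2 have equivalent 2-uniformly smooth norms [LT, §1.f]. Together with [NPSS], Theorem B therefore shows that *a Banach lattice has the Lipschitz extension property into $\ell_2$ if and only if it has type 2.*

## 6. Proof of Theorem C

Say that $X$ has **property (S)** if there is $\kappa$ such that
$$\sum_ra_r(u)^2\le\kappa^2\rho(u)^2\qquad\text{for all }u:\ell_2^N\to X.$$
Hilbert spaces have (S) with $\kappa=1$, by (1).

**Proposition 5.** *Let $X_1,X_2$ have (S) with constants $\kappa_1,\kappa_2$, and let $E_i\subset X_i$ be subspaces. Every bilinear form $B$ on $E_1\times E_2$ extends to $X_1\times X_2$ with norm at most $2\kappa_1\kappa_2\|B\|$.*

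*Proof.* Assume $\|B\|\le1$. Let $z\in E_1\otimes E_2$ have projective norm less than 1 in $X_1\otimes X_2$. By the Hahn–Banach theorem, it suffices to prove $|B(z)|\le2\kappa_1\kappa_2$.

Write $z=\sum ue_i\otimes ve_i$ with $\sum\|ue_i\|^2\le1$ and $\sum\|ve_i\|^2\le1$. Identify $z$ with $uv^*:X_2^*\to X_1$. Let $P$ be the orthogonal projection onto the range of $v^*$, and put $u'=uP$. Let $P'$ be the orthogonal projection onto the range of $u'^*$, and put $v'=vP'$. Then
$$u'v'^*=uv^*,\qquad \operatorname{ran}u'=\operatorname{ran}(uv^*)\subset E_1,\qquad \operatorname{ran}v'=\operatorname{ran}(vu^*)\subset E_2.$$
Thus $B(z)=\operatorname{tr}M$, where $M_{ij}=B(u'e_i,v'e_j)$.

Restricting both variables to subspaces of codimension less than $r$ changes $M$ by a matrix of rank at most $2r-2$. So the singular values of $M$ satisfy $s_{2r-1}(M)\le a_r(u')a_r(v')$. Therefore
$$|B(z)|\le2\sum_ra_r(u')a_r(v')\le2\kappa_1\kappa_2\,\rho(u')\rho(v')\le2\kappa_1\kappa_2.\qquad∎$$

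Let $\mathcal T$ be the 2-convexified Tsirelson space, with basis $(t_i)$, and put $\mathcal T_{>r}=\overline{\operatorname{span}}\{t_i:i>r\}$. We use two known facts; see [CS], [J] and [P2, Ch. 13].

**(T1)** The space $\mathcal T$ is reflexive and not isomorphic to a Hilbert space. It is 2-convex and $q$-concave for every $q>2$. Hence [LT, §1.f] it has type 2 and an equivalent norm satisfying, for some $L\ge1$,
$$\|x+y\|^2+\|x-y\|^2\le2\|x\|^2+L\|y\|^2.\tag{8}$$

**(T2)** For every primitive recursive function $\phi$ there is $C$ such that, for all $r$, every subspace of $\mathcal T_{>r}$ of dimension at most $\phi(r)$ is $C$-isomorphic to a Euclidean space.

Fact (T2) combines three standard results. Any $r$ disjoint unit vectors in $\mathcal T_{>r}$ are uniformly equivalent to an orthonormal system [CO]. The basis is equivalent to each of its primitive recursive subsequences [Be]. Finally, an $m$-dimensional subspace of $\mathcal T_{>r}$ 2-embeds into the span of $N(m)$ disjoint vectors there, with $N$ primitive recursive; see [J].

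**Proposition 6.** *The space $X=\mathcal T^*$ has (S).*

*Proof.* Give $\mathcal T$ a norm satisfying (8), and give $X$ the dual norm. Define
$$n_0=1,\qquad r_j=(3n_{j-1})^{2n_{j-1}},\qquad n_j=25^{r_j}\qquad(j\ge1).$$
Then $n_{j+1}$ is a fixed primitive recursive function of $r_j$. By (T2), there is $C$ such that, for all $j$, the subspaces of $\mathcal T_{>r_j}$ of dimension at most $n_{j+1}$ are $C$-Euclidean.

Fix $u:\ell_2^N\to X$, and choose $J$ with $n_J\ge\operatorname{rank}u$. Adding zero columns changes neither side of (S), so we may assume $N\ge2n_{J+1}$.

For $j=1,\dots,J$ we construct a subspace $Y_j\subset\mathcal T$ of dimension at most $n_{j+1}$. It will detect the numbers $a_r(u)$ with $n_j<r\le n_{j+1}$.

*Step 1: separation from earlier blocks.* The space $V_j=\sum_{i\le j-2}Y_i$ has dimension at most $2n_{j-1}$. Its unit sphere has a $(1/n_{j-1})$-net with at most $r_j$ points. Choose a norming functional for each net point. Let $Z_j$ be the intersection of their kernels with $\mathcal T_{>r_j}$. Then $\operatorname{codim}Z_j\le2r_j$.

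If $v$ is a net point and $z\in Z_j$, then $\|v-z\|\ge\|v\|$. So (8) gives $\|v+z\|^2\le\|v\|^2+L\|z\|^2$. By approximation and scaling,
$$\|v+z\|^2\le(1+1/n_{j-1})^2\big(\|v\|^2+L\|z\|^2\big)\qquad(v\in V_j,\ z\in Z_j).\tag{9}$$

*Step 2: $Z_j$ norms a large subspace of $X$.* The annihilator $Z_j^\perp\subset X$ has dimension at most $2r_j$. Its unit sphere has a $\frac12$-net with at most $5^{2r_j}=n_j$ points. Let $W_j\subset X$ be the common kernel of norming functionals for these points, so that $\operatorname{codim}W_j\le n_j$.

For $x\in W_j$ and $x'\in Z_j^\perp$ we have $\|x'\|\le2\|x-x'\|$, and hence $\|x\|\le3\|x-x'\|$. Thus
$$\max_{z\in B_{Z_j}}\langle x,z\rangle=\operatorname{dist}(x,Z_j^\perp)\ge\|x\|/3\qquad(x\in W_j).$$

*Step 3: choice of $Y_j$.* Choose successively orthonormal vectors $b_1,\dots,b_{n_{j+1}}\in u^{-1}(W_j)$ with $\|ub_i\|\ge a_{n_j+i}(u)$. This is possible because the $i$th vector is chosen in a subspace of codimension less than $n_j+i$. By Step 2, there are $z_i\in B_{Z_j}$ with $\langle ub_i,z_i\rangle\ge\|ub_i\|/3$. Let $Y_j\subset Z_j$ be their span.

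Take an isomorphism $B_j$ from a Euclidean space $H_j$ onto $Y_j$ with $\|B_j\|\le1$ and $\|B_j^{-1}\|\le C$. Regard $B_j$ as a map into $\mathcal T$. Its adjoint satisfies $|B_j^*ub_i|\ge\|ub_i\|/(3C)$. Hence
$$\sum_{n_j<r\le n_{j+1}}a_r(u)^2\le9C^2\|B_j^*u\|_{HS}^2.\tag{10}$$

*Step 4: assembling the blocks.* We have $\prod_j(1+1/n_{j-1})\le3$. Iterating (9) separately over even and odd $j$ gives
$$\Big\|\sum_jy_j\Big\|^2\le18L\sum_j\|y_j\|^2\qquad(y_j\in Y_j).$$
By duality, $A=(B_j^*)_j:X\to(\bigoplus H_j)_2$ has $\|A\|^2\le18L$. Now (10) and (1) give
$$\sum_ra_r(u)^2\le n_1\|u\|^2+9C^2\|Au\|_{HS}^2\le(n_1+162C^2L)\,\rho(u)^2.\qquad∎$$

*Proof of Theorem C.* Apply Proposition 5 to the pairs $(X,X)$ and $(X,\ell_2)$. This gives both extension statements. Since $\mathcal T$ has type 2, $X$ has cotype 2. If $X$ also had type 2, Kwapień's theorem would make it isomorphic to a Hilbert space, contrary to (T1). ∎

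## 7. Proof of Theorem D

### 7.1. From polynomials to group algebras

Let $M_N$ denote the $N\times N$ matrices with the operator norm. We first show that the pairs $(X,M_N)$ split with a common constant.

Let $T:E\to M_N$ and $h:E\to H$ satisfy (4), and let $F\supset E$ be finite-dimensional. Put $H'=H\oplus_2\mathbb R^N\oplus_2\mathbb R^N\oplus_2\mathbb R^{k-3}$. The formula
$$P(x,hx,\xi,\eta,t)=\langle T(x)\xi,\eta\rangle\,t_1\cdots t_{k-3}$$
defines a $k$-homogeneous polynomial of norm at most 1 on a subspace of $F\oplus_1H'$. Extend it by Lemma 4, and let $\check P$ be the symmetric $k$-linear form of the extension. Define
$$\langle\tilde T(x,y)\xi,\eta\rangle=k!\,\check P\big((x,y),\xi,\eta,e_1,\dots,e_{k-3}\big),$$
with each argument placed in its own summand. Then $\tilde T(x,hx)=Tx$. By polarization, the norm of $\tilde T$ on $F\oplus_1H$ is at most $k^k$ times the constant of Lemma 4. This proves the claim.

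For a countable group $\Gamma$, let $\mathcal L(\Gamma)$ be the algebra of real functions $c$ that act boundedly on $\ell_2(\Gamma)$ by left convolution. Write $\|c\|$ for the operator norm, $|c|\le\|c\|$ for the $\ell_2$ norm, and $\tau(c)=c(e)$ for the trace. If $q$ is a projection, then $|\tau(cq)|\le\|c\|\tau(q)$.

**Lemma 7.** *There is $\lambda\ge1$ such that, for every countable residually finite $\Gamma$, condition (4) implies (5) with $Y=\mathcal L(\Gamma)$, provided $T$ takes finitely supported self-adjoint values.*

*Proof.* Choose regular representations $\pi_n$ of finite quotients of $\Gamma$ whose normalized traces satisfy $\tau_n(\pi_n(c))\to\tau(c)$ for finitely supported $c$.

Take a finite $\frac12$-net of the unit sphere of $E$ for the norm $\|x\|+|hx|$. For a net point $x$, the proportion of eigenvalues of $\pi_n(Tx)$ outside $[-2,2]$ is at most $4^{-r}\tau_n(\pi_n(Tx)^{2r})$ for every $r$. It therefore tends to 0.

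Let $q_n$ be the orthogonal projection onto the intersection, over the net, of the spectral subspaces for $[-2,2]$. Then
$$\tau_n(q_n)\to1,\qquad \|\pi_n(Tx)q_n\|\le4(\|x\|+|hx|)\quad(x\in E).$$
By the matrix case, $\pi_n(Tx)q_n=T_{1,n}x+T_{2,n}hx$, with bounds depending only on $X$ and $k$.

Fix a free ultrafilter. To a bounded sequence of matrices $(A_n)$ associate the function $c(\gamma)=\lim\tau_n(A_n\pi_n(\gamma^{-1}))$. For finitely supported $a,b$,
$$|\langle c*a,b\rangle|=\big|\lim\tau_n(\pi_n(b)^*A_n\pi_n(a))\big|\le\sup_n\|A_n\|\,|a|\,|b|.$$
So $(A_n)\mapsto c$ is a linear contraction into $\mathcal L(\Gamma)$. It sends $(\pi_n(Tx)q_n)$ to $Tx$. Apply it to $(T_{1,n})$ and $(T_{2,n})$. ∎

Finite direct products and free products of residually finite groups are residually finite [Gr]. We also use Voiculescu's inequality [V]: if the $c_i$ are self-adjoint, have trace zero, and are supported on different factors of a free product, then
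$$\Big\|\sum c_i\Big\|\le\max\|c_i\|+2\Big(\sum|c_i|^2\Big)^{1/2}.\tag{11}$$
To see this, let $P_i$ project onto the reduced words beginning in the $i$th factor. These projections are mutually orthogonal, $(1-P_i)c_i(1-P_i)=0$, and $\|c_i(1-P_i)\|=|c_i|$. Summing the three remaining corners of $c_i$ separately gives (11).

### 7.2. Type 2

Let $u$ be $s$-large with respect to $p$. Put $\varepsilon=1/(14\lambda)$ and $I=\{i:p_i\le\varepsilon^2\}$. Since $sp_i\le\|ue_i\|\le\rho(u)$,
$$s\sum_{i\notin I}p_i\le\varepsilon^{-2}\rho(u).\tag{12}$$
We may assume that $I$ is nonempty. For $i\in I$, choose an integer $d(i)\ge0$ with
$$\varepsilon^2/2<2^{d(i)}p_i\le\varepsilon^2.$$

For each binary word $t$, let $A_t$ be the elementary abelian 2-group with basis $\{\gamma_{i,t}:i\in I,\ d(i)=|t|\}$. Define groups by downward recursion:
$$\Gamma_t=\{e\}\ \text{ if }|t|>\max d(i),\qquad \Gamma_t=A_t\times(\Gamma_{t0}*\Gamma_{t1})\ \text{ otherwise}.$$
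The group $\Gamma=\Gamma_\emptyset$ is residually finite, and generators lying along one branch commute. Put
$$\Phi\alpha=\sum_{i\in I}p_i\alpha_i\sum_{|t|=d(i)}\gamma_{i,t}.$$

Let $\Phi_t$ be the part of this sum supported on $\Gamma_t$. Then $|\Phi_t|\le2^{-|t|/2}\varepsilon\|\alpha\|_2$, and (11) gives
$$\|\Phi_t\|\le\sum_{d(i)=|t|}p_i|\alpha_i|+\max\{\|\Phi_{t0}\|,\|\Phi_{t1}\|\}+2|\Phi_t|.$$
Since $2\sum_{d\ge0}2^{-d/2}<7$, iteration yields
$$\|\Phi\alpha\|\le\|\alpha\|_1+7\varepsilon\|\alpha\|_2.$$
Apply Lemma 7 with $T(u\alpha)=s\Phi\alpha$ and $h(u\alpha)=7s\varepsilon\alpha\in L_2(p)$. We obtain
$$s\Phi=T_1u+7s\varepsilon T_2.\tag{13}$$

Choose a branch uniformly at random, and let $\gamma_i$ be the generator $\gamma_{i,t}$ on that branch. For a linear map $\Psi:\mathbb R^m\to\mathcal L(\Gamma)$, define
$$\Lambda(\Psi)=\mathbb E\sum_{i\in I}\tau\big((\Psi e_i)\gamma_i\big).$$
Then $\Lambda(\Phi)=\sum_{i\in I}p_i$. Each $\gamma_i$ is uniform on $2^{d(i)}$ group elements, and $\sum2^{-d(i)}\le2/\varepsilon^2$. So Cauchy–Schwarz and (1) give
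$$|\Lambda(T_1u)|\le\sum_{i\in I}2^{-d(i)/2}|T_1ue_i|\le\sqrt2\,\varepsilon^{-1}\lambda\rho(u).$$

On a fixed branch, the elements $q_\sigma=\prod_{i\in I}(1+\sigma_i\gamma_i)/2$, for $\sigma\in\{\pm1\}^I$, are projections with sum 1. Moreover $\gamma_i=\sum_\sigma\sigma_iq_\sigma$. Extending $\sigma$ by zero outside $I$, we get
$$\Big|\sum_{i\in I}\tau\big((T_2e_i)\gamma_i\big)\Big|=\Big|\sum_\sigma\tau\big((T_2\sigma)q_\sigma\big)\Big|\le\lambda.$$
Hence $|\Lambda(T_2)|\le\lambda$. Applying $\Lambda$ to (13) and adding (12) gives
$$s\le\big(\varepsilon^{-2}+\sqrt2\,\varepsilon^{-1}\lambda\big)\rho(u)+s/2.$$
By Corollary 3, $X$ has type 2.

### 7.3. Weak cotype 2 and unconditional structure

We claim that there is $C$ such that, for all $u:\ell_2^n\to X$, orthonormal $b_1,\dots,b_r$, and $f_1,\dots,f_r\in B_{X^*}$,
$$\Big(\sum_if_i(ub_i)^2\Big)^{1/2}\le C\ell(u)+\frac12\Big(\sum_{i,j}f_j(ub_i)^2\Big)^{1/2}.\tag{14}$$

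Choose $\delta=2^{-d}$ with $2\lambda\sqrt\delta\le\frac12$. In the group algebra of $(\mathbb Z/2)^{d+1}$, with generators $\gamma_0,\dots,\gamma_d$, put $c=\gamma_0\prod_{j=1}^d(1+\gamma_j)/2$. This element is self-adjoint with trace zero, and $c^2$ is a projection of trace $\delta$.

Let $c_1,\dots,c_r$ be its copies in the free product of $r$ copies of this group. By (11), the maps
$$Tx=\sum f_i(x)c_i,\qquad hx=2\sqrt\delta\,(f_i(x))_i$$
satisfy (4) on the range of $u$. Split them by Lemma 7.

We have $\tau((Tx)c_i)=\delta f_i(x)$. Also $|\tau(bc_i)|\le\min\{\sqrt\delta\,|b|,\ \delta\|b\|\}$ for every $b\in\mathcal L(\Gamma)$. Therefore
$$|f_i(x)|\le\delta^{-1/2}|T_1x|+\lambda|hx|.$$
Put $x=ub_i$, take the $\ell_2$ norm in $i$, and use (1). This proves (14).

*Weak cotype 2.* Put $M=\max_r\sqrt r\,a_r(u)$. Suppose $a_{2r-1}(u)>0$, and choose $G$ of codimension less than $r$ with $\|u|_G\|=a_r(u)$. Choose successively orthonormal $b_1,\dots,b_r\in G$ with $\|ub_i\|\ge a_{2r-1}(u)$, and let $f_i$ norm $ub_i$. For each $j$ we have $\sum_if_j(ub_i)^2\le a_r(u)^2$. So (14) gives
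$$\sqrt r\,a_{2r-1}(u)\le C\ell(u)+M/2.$$
It follows that $M\le\sqrt2\,(C\ell(u)+M/2)$, and hence $M\le5C\ell(u)$. This is weak cotype 2 [MP]. Together with type 2, it makes $X$ a weak Hilbert space.

*Unconditional sequences.* Let $(x_i)$ be a normalized $\beta$-unconditional sequence. Extend its biorthogonal functionals to $X$ with norm at most $\beta$. Apply (14) with $ue_i=\alpha_ix_i$, $b_i=e_i$ and $f_i=x_i^*/\beta$. This gives $|\alpha|\le2C\beta\,\ell(u)$. Type 2 gives $\ell(u)\le C'|\alpha|$.

Since $X$ has type 2, it has finite cotype, so Gaussian and Rademacher averages are equivalent. By unconditionality, $\|\sum\alpha_ix_i\|$ is equivalent to $|\alpha|$, with constants depending only on $X$ and $\beta$. This proves the assertion for spaces with an unconditional basis. For a lattice, apply it to finite disjoint sequences and use [LT, Theorem 1.b.12]. ∎

## 8. What remains open

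Theorem D does not settle whether extension in degree at least 3 characterizes Hilbert space among all Banach spaces. It confines any counterexample to the weak Hilbert spaces of type 2 that are not isomorphic to a lattice. Also, Theorem A uses a subspace of $L_1$ as its target, and I do not know whether $\ell_1$ itself suffices.
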